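\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\title[Skew products with zero Lyapunov exponents]{The Bernoulli property for semisimple skew products with zero Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

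\begin{abstract}
We decide when a skew product $f(x,y)=(g(x),A(x)y)$ on $M\times G/\Gamma$ is Bernoulli if the Lyapunov exponents of $A$ vanish. Here $g$ is Anosov, $G$ is semisimple, $\Gamma$ is an irreducible cocompact lattice, and $A$ is a fiber bunched cocycle with a nonzero exponent on some periodic orbit. We prove that $f$ always has the K-property, and that it is Bernoulli if and only if the algebraic hull of $A$ has exponential volume growth. In particular, triangular $PSL_2\R$ cocycles with zero drift give Bernoulli systems unless they can be diagonalized, contrary to an expectation of Dolgopyat, Kanigowski and Rodriguez Hertz. The proof rests on a zero-one law for the very weak Bernoulli property.
\end{abstract}

\maketitle

\section{Introduction}

A measure preserving system is \emph{Bernoulli} if it is isomorphic to the shift of an i.i.d.\ process. It has the \emph{K-property} if each of its nontrivial factors has positive entropy. Bernoulli systems are K, and skew products with vanishing fiber exponents are the classical smooth examples in which the converse fails.

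We study the maps
\begin{equation}\label{eq:f}
f:(M\times N,\mu\times\nu)\to(M\times N,\mu\times\nu),\qquad f(x,y)=(g(x),A(x)y).
\end{equation}
The base $g$ is a topologically mixing $C^{1+\alpha}$ Anosov diffeomorphism, and $\mu$ is the equilibrium state of a H\"older potential, for instance an invariant volume. The fiber is $N=G/\Gamma$ with its Haar probability $\nu$, where $G\subset SL_d\R$ is a connected semisimple Lie group without compact factors and $\Gamma$ is an irreducible cocompact lattice. The group $PSL_2\R$ is included through its adjoint representation. The cocycle $A:M\to G$ is $\beta$-H\"older.

Write $\|h\|$ for the operator norm of $\Ad h$, and define $A_n$ by $f^n(x,y)=(g^nx,A_n(x)y)$, so that $A_n(x)=A(g^{n-1}x)\cdots A(x)$ for $n>0$. The top Lyapunov exponent is $\lambda(A)=\lim\frac1n\int\log\|A_n\|\,d\mu$. We call $A$ \emph{fiber bunched} if, for some $C>0$ and $\theta<1$,
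\[
\|A_n(x)\|\,\|Dg^n|E^s_x\|^\beta\le C\theta^n,\qquad \|A_{-n}(x)\|\,\|Dg^{-n}|E^u_x\|^\beta\le C\theta^n\qquad(x\in M,\ n\ge0).
\]
For smooth $A$ and $\beta=1$, this says that $f$ is partially hyperbolic with the fibers as center leaves. If $g^kp=p$, the matrix $A_k(p)$ is a \emph{periodic return}. We say that $A$ has a \emph{nonzero periodic exponent} if some periodic return has an eigenvalue off the unit circle. Finally, the \emph{algebraic hull} of $A$ is the smallest real algebraic subgroup $L\subset SL_d\R$ such that $A$ is measurably cohomologous to an $L$-valued cocycle. It is unique up to conjugacy \cite{Zi}.

\begin{theorem}\label{thm:main}
Suppose that $A$ is fiber bunched, has a nonzero periodic exponent, and satisfies $\lambda(A)=0$. Then $f$ has the K-property. Moreover, $f$ is Bernoulli if and only if the algebraic hull of $A$ has exponential volume growth.
\end{theorem}

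The growth condition is easy to read off. Under these hypotheses the identity component of the hull is $(KD)\ltimes U$, with $K$ compact, $D$ diagonalizable over $\R$, and $U$ unipotent. The growth is polynomial if $D$ commutes with $U$, and exponential otherwise.

\subsection{Historical Background}

Most proofs of the Bernoulli property for smooth systems descend from the coupling argument of Ornstein and Weiss \cite{OW}. Kanigowski \cite{Kan} adapted it to homogeneous systems whose center direction grows. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} then proved that every exponentially mixing diffeomorphism preserving a smooth measure is Bernoulli. Doucette \cite{Do} showed that \eqref{eq:f} is Bernoulli when $G=PSL_2\R$, the cocycle is $C^{1+\alpha}$, $\lambda(A)>0$, and the base is any exponentially mixing diffeomorphism with a smooth invariant measure. Dong and Qiao \cite{DQ} treat abelian cocycles with nonzero drift over Gibbs measures. Our starting point is the following question.

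\begin{question}[\cite{Do}]\label{q}
Which skew products over a Bernoulli map are themselves Bernoulli?
\end{question}

When $\lambda(A)=0$ and the fiber action has positive entropy, the known answers were negative. Kalikow \cite{Kal} proved that the $T,T^{-1}$ transformation is K but not Bernoulli, and Rudolph \cite{Ru2} obtained smooth versions with the geodesic flow in the fiber. Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} extended this to diagonal cocycles of any rank. The positive results of \cite{DK,No} concern fiber flows of zero entropy.

The first case beyond diagonal cocycles is that of triangular $SL_2\R$ cocycles with zero drift. It is discussed in \cite[Section 10]{DKRH}, where the authors consider it likely that such skew products are not Bernoulli. Theorem \ref{thm:main} shows that they typically are.

\begin{cor}\label{cor:example}
Let $g=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\mathbb T^2$ with Lebesgue measure, let $G=PSL_2\R$, and for $s\in\R$ let
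\[
A(x)=\begin{pmatrix}e^{\tau(x)}&s\\0&e^{-\tau(x)}\end{pmatrix},\qquad \tau(x)=\tfrac14\sin2\pi x_1 .
\]
For every $s$ we have $\lambda(A)=0$, and $f$ is a real analytic K-diffeomorphism. It is Bernoulli if and only if $s\neq0$.
\end{cor}

Together with Doucette's theorem, Theorem \ref{thm:main} answers Question \ref{q} for fiber bunched $PSL_2\R$ cocycles with a hyperbolic periodic return. Up to a finite cover, the examples of Kalikow and Rudolph are the only obstruction.

\begin{cor}\label{cor:psl2}
Let $\mu$ be smooth and $G=PSL_2\R$. Let $A$ be $C^{1+\alpha}$ and fiber bunched, with a hyperbolic periodic return. Then $f$ fails to be Bernoulli if and only if $\lambda(A)=0$ and $A$ preserves a measurable field of unordered pairs of distinct lines in $\R^2$.
\end{cor}

\subsection{Novelties in this work and future outlook}

The couplings of \cite{Kan,DKRH,Do} spend a time $\e n$ bringing two orbits very close, and then let them travel together until time $n$. This works because exponential equidistribution beats subexponential divergence. When $\lambda(A)=0$ there is no such gap. The divergence up to time $n$ is about $e^{\sqrt n}$, while the precision typically available at time $\e n$ is only about $e^{-\sqrt{\e n}}$.

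We use atypical orbits instead. With a small probability that does not depend on $n$, the diagonal part of the cocycle rises during the time $\e n$ by a large multiple of $\sqrt n$. If $D$ does not commute with $U$, this rise amplifies the randomness in the unipotent part enough to equidistribute the fiber at the required scale (Proposition \ref{prop:equi}). We can thus couple a small fixed fraction of the orbits. A zero-one law (Proposition \ref{prop:01}) then shows that any fixed fraction suffices. This law is in the spirit of the nesting arguments for loosely Bernoulli systems \cite{ORW}, and its proof uses Marton's coupling by relative entropy \cite{Ma}.

For the converse we follow the multiscale scheme of \cite{Kal}, with independence supplied by exponential mixing as in \cite{DDKN}. We must allow a unipotent part, which may have a drift and makes the center direction grow. The argument needs only that the cocycle has polynomially many positions.

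Two cases are not treated here: cocycles that are not fiber bunched, and cocycles all of whose periodic exponents vanish, such as those with values in a horocycle subgroup.

\subsection{Outline of Paper}

Sections \ref{sec:base} and \ref{sec:fiber} collect standard facts about the base and the fiber. Section \ref{sec:cocycle} puts the cocycle in a normal form, and Section \ref{sec:K} proves the K-property. Sections \ref{sec:exp} and \ref{sec:poly} contain the main estimates, for hulls of exponential and of polynomial growth respectively. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}.

The constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line. Unless we say otherwise, they depend only on the system.

\section{The base dynamics}\label{sec:base}

A Markov partition identifies $(M,g,\mu)$ with a mixing subshift of finite type $(X,T)$ carrying a Gibbs measure, which we still call $\mu$. The coding map is H\"older, onto and finite-to-one \cite{Bo}.

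Let $X^-$ be the space of pasts $u=(\dots,x_{-1},x_0)$, and let $\mu^-$ be the marginal of $\mu$ on it. Put $\dist(u,u')=2^{-j}$ if $u$ and $u'$ share exactly their last $j$ letters. We write $uw$ for the past obtained by appending a word $w$. All concatenations are understood to be admissible.

Let $\PP_u$ be the conditional law of $x_1x_2\cdots$ given the past $u$. We also view it as a measure on words of any given length. Under $\PP_u$ the pasts $u_k=ux_1\cdots x_k$ form a Markov chain. The following facts are standard; see \cite{Bo,PP}, and \cite{GH} for (c).

\begin{lemma}\label{lem:gibbs}
The measures $\PP_u$ can be defined for all $u\in X^-$ so that the following hold.
\begin{enumerate}[(a)]
\item The transition probabilities $\PP_u(a)$ are H\"older in $u$, and are bounded below when $ua$ is admissible. If $u$ and $u'$ end in the same letter, then $\PP_u\le C\,\PP_{u'}$.
\item Let $\phi:X^-\to\R$ be H\"older with mean zero, and put $\phi_n=\sum_{k=1}^n\phi(u_k)$. Then $|\EE_u\phi(u_n)|\le C\theta^n$. Consequently $\phi_n+\psi(u_n)$ is a martingale with bounded increments, where $\psi(u)=\sum_{k\ge1}\EE_u\phi(u_k)$ is bounded.
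\item If moreover $\phi$ is not a coboundary, there is $\varsigma>0$ such that
\[
\left|\PP_u(\phi_n\le t\varsigma\sqrt n)-\Phi(t)\right|\le C/\sqrt n\qquad\text{for all }u,t,n,
\]
where $\Phi$ is the standard normal distribution function.
\end{enumerate}
\end{lemma}

\section{Geometry of the fiber $N$}\label{sec:fiber}

After a conjugation, $G$ is closed under transposition. We give its Lie algebra the Frobenius inner product. Then $\|h\|=\|h^{-1}\|\ge1$, and
\[
\ell(h):=\log\|h\|
\]
is subadditive. If $|h|$ is the operator norm on $\R^d$, the Cartan decomposition gives $c\,\ell(h)\le\log|h|\le C\ell(h)$.

We use the associated right-invariant metric on $G$ and the quotient metric on $N$. They satisfy
\begin{equation}\label{eq:metric}
\dist(hy,hy')\le\|h\|\dist(y,y'),\qquad \dist(hy,h'y)\le\dist(h,h').
\end{equation}
Fix $r_{\rm inj}<1$ such that, for every $y\in N$, the map $Y\mapsto\exp(Y)y$ is $2$-bi-Lipschitz on $\{|Y|<r_{\rm inj}\}$ and its image contains the ball of radius $r_{\rm inj}/2$ about $y$.

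\begin{theorem}[Exponential mixing]\label{thm:mix}
There is $\kappa>0$ such that for all $h\in G$ and all Lipschitz $\phi,\psi:N\to\R$,
\[
\left|\int\phi(hy)\psi(y)\,d\nu-\nu(\phi)\nu(\psi)\right|\le C\|h\|^{-\kappa}\|\phi\|_{\Lip}\|\psi\|_{\Lip}.
\]
\end{theorem}

For smooth functions this is the decay of matrix coefficients \cite[Section 3]{KM}, together with the strong spectral gap for irreducible lattices (see the introduction of \cite{KS}). The Lipschitz version follows by smoothing. Applying it in each variable in turn gives, for Lipschitz $\phi$ on $N\times N$,
\begin{equation}\label{eq:mix2}
\iint\phi(hy,h'y')\phi(y,y')\,d\nu\,d\nu\le\Big(\iint\phi\,d\nu\,d\nu\Big)^2+C\left(\|h\|^{-\kappa}+\|h'\|^{-\kappa}\right)\|\phi\|_{\Lip}^2 .
\end{equation}

\section{The cocycle $A$}\label{sec:cocycle}

From now on $A$ satisfies the hypotheses of Theorem \ref{thm:main}, and we regard it as a cocycle over $X$.

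\subsection{Holonomies}

Fiber bunching gives the holonomies
\[
H^s_{x,x'}=\lim_{n\to\infty}A_n(x')^{-1}A_n(x),\qquad H^u_{x,x'}=\lim_{n\to\infty}A_{-n}(x')^{-1}A_{-n}(x),
\]
for $x'$ in the stable, respectively unstable, set of $x$ \cite{BGV}. On local stable and unstable sets the convergence is uniformly exponential, so the holonomies are H\"older in $(x,x')$ there. Both families satisfy $H_{x',x''}H_{x,x'}=H_{x,x''}$ and $A(x')H_{x,x'}=H_{Tx,Tx'}A(x)$.

We need the invariance principle in the following form. It applies because Gibbs measures have full support and local product structure.

\begin{theorem}[{\cite[Theorem D]{AV}}]\label{thm:AV}
Let $G$ act smoothly on a compact manifold $Z$. Suppose that a probability measure on $X\times Z$ is invariant under $(x,z)\mapsto(Tx,A(x)z)$, projects to $\mu$, and has zero Lyapunov exponents along $Z$. Then it has a disintegration $x\mapsto m_x$ that is continuous and invariant under $H^s$ and $H^u$.
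\end{theorem}

\begin{lemma}\label{lem:normal}
There is a H\"older map $P:X\to G$ such that $\tilde A(x)=P(Tx)^{-1}A(x)P(x)$ has the following properties.
\begin{enumerate}[(a)]
\item $\tilde A(x)$ depends only on the coordinates $x_i$ with $i\le1$.
\item Let $Z$ be the Furstenberg boundary of $G$, or the projective space of a rational representation of $SL_d\R$. Every probability measure on $X\times Z$ that is invariant under $(x,z)\mapsto(Tx,\tilde A(x)z)$ and projects to $\mu$ has the form $\mu\times m$, where $m$ is fixed by every $\tilde A(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p\in X$. For each letter $a$, choose $z^a$ in the unstable set of $p$ with $z^a_0=a$. Given $x$ with $x_0=a$, let $\bar x$ agree with $x$ in the coordinates $\le0$ and with $z^a$ in the coordinates $\ge0$. Set
\[
P(x)=H^u_{\bar x,x}\,H^s_{z^a,\bar x}\,H^u_{p,z^a}.
\]
If $x$ and $x'$ agree in the coordinates $\le1$, then $P(x')=H^u_{x,x'}P(x)$ and $P(Tx')=H^u_{Tx,Tx'}P(Tx)$. Hence $\tilde A(x')=\tilde A(x)$, which is (a).

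For (b), use $P$ to turn the given measure into an invariant measure for $A$. The derivative of $h^{\pm1}$ on $Z$ is bounded by $C\|h\|^C$, so $\lambda(A)=0$ forces the exponents along $Z$ to vanish. By Theorem \ref{thm:AV}, $m_x=P(x)m_p$ for every $x$. Thus the given measure is $\mu\times m_p$. Invariance and continuity give $\tilde A(x)m_p=m_p$ for all $x$.
\end{proof}

\subsection{Reduction to a connected hull}

\begin{prop}\label{prop:reduction}
The algebraic hull $L$ of $A$ is amenable, and can be chosen so that its identity component $L^\circ$ lies in $G$. There are a mixing subshift of finite type with a Gibbs measure, and a H\"older cocycle $B$ over it depending only on the coordinates $\le1$, such that:
\begin{enumerate}
\item the skew product $F$ with cocycle $B$ and fiber $N$ is a finite extension of an iterate $f^q$;
\item $B$ takes values in $L^\circ$, $\lambda(B)=0$, and every periodic return of $A$ has a power conjugate to a periodic return of $B$;
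\item no measurable $L^\circ$-valued conjugacy takes $B$ into an algebraic subgroup of $L$ of dimension less than $\dim L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H\subset G$ be the group generated by the values of $\tilde A$, and let $L$ be its Zariski closure. Then $L^\circ\subset G$, because $G$ is the identity component of its own Zariski closure.

By Chevalley's theorem, for each algebraic subgroup $L'$ the space $SL_d\R/L'$ embeds equivariantly in a projective space as in Lemma \ref{lem:normal}. A measurable reduction of $A$ to $L'$ gives an invariant measurable map $X\to SL_d\R/L'$ for $\tilde A$. By Lemma \ref{lem:normal}(b), applied to the measure on its graph, this map is constant and its value is fixed by $H$. So $L$ is conjugate into $L'$, and $L$ is the hull.

An invariant measure as in Lemma \ref{lem:normal}(b) exists by compactness, so $H$ fixes a probability measure on the Furstenberg boundary. The stabilizer of such a measure is amenable and has finite index in its Zariski closure (\cite{Mo}, \cite[Section 3.2]{Zi}). Thus $L$ is amenable.

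The group $\Omega=HL^\circ/L^\circ$ is finite, and the class of $\tilde A(x)$ in it is locally constant. Hence $\tilde T(x,\omega)=(Tx,\tilde A(x)\omega)$ is a subshift of finite type on $X\times\Omega$, in which the past of $(x,\omega)$ consists of $\omega$ and the past of $x$. It preserves the product of $\mu$ with the uniform measure. This measure has full support, so for some $q$ the space splits into finitely many clopen sets on which $\tilde T^q$ is a mixing subshift.

Let $X_0$ be one of these sets. The normalized restriction of the measure to $X_0$ has H\"older transition probabilities, so it is Gibbs. It projects to $\mu$ because $T^q$ is ergodic. In particular $X_0$ projects onto $X$. Choose representatives $s(\omega)\in H$ and put
\[
B(x,\omega)=s(\tilde A_q(x)\omega)^{-1}\,\tilde A_q(x)\,s(\omega)\in L^\circ .
\]
This is a cocycle over $(X_0,\tilde T^q)$ with the required dependence on coordinates. Property (1) is clear. So is (2), since periodic points lift through finite-to-one factor maps.

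For (3), suppose that $B$ reduces to $L'\subset L$. This gives a measurable map $\varphi:X_0\to L/L'$ with $\varphi(\tilde T^q(x,\omega))=\tilde A_q(x)\varphi(x,\omega)$. Push the measure on $X_0$ forward by $(x,\omega)\mapsto(x,\varphi(x,\omega))$, and average over $q$ iterates. The result is invariant for $\tilde A$, and its fiber measures are finitely supported in $L/L'$. By Lemma \ref{lem:normal}(b), $H$ has a finite orbit in $L/L'$. A finite index subgroup of $H$ therefore lies in a conjugate of $L'$, so $\dim L'=\dim L$.
\end{proof}

From now on $(X,T,\mu)$ denotes the new subshift, and $F(x,y)=(Tx,B(x)y)$. We regard $B(x)$ as a function of the past $\cdots x_0x_1$. For a word $w=w_1\cdots w_n$ we write
\[
B(u|w)=B(uw_1\cdots w_n)\cdots B(uw_1w_2)B(uw_1).
\]
Thus $B_n(x)=B(u|x_1\cdots x_n)$, where $u$ is the past of $x$.

\subsection{Growth of the cocycle}

Since $L$ is amenable, its Levi decomposition gives
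\[
L^\circ=(KD)\ltimes U.
\]
Here $U$ is the unipotent radical, $K$ is compact, and $D=\exp\mathfrak d$ is diagonalizable over $\R$ and commutes with $K$. A connected Lie group has polynomial growth if all eigenvalues of its adjoint representation have modulus one, and has exponential growth otherwise \cite{Gu,Je}. So
\begin{equation}\label{eq:growth}
L\text{ has exponential growth}\iff D\text{ does not commute with }U.
\end{equation}
Let $\Pi:L^\circ\to\mathfrak d$ be the homomorphism that kills $KU$ and inverts $\exp$ on $D$. Put $\tau=\Pi\circ B$ and $S_n=\Pi(B_n)$. Then $S_n$ is the Birkhoff sum of the H\"older function $\tau$.

\begin{lemma}\label{lem:growth}
The following hold.
\begin{enumerate}[(a)]
\item $\ell(h)\ge c|\Pi h|$ for $h\in L^\circ$.
\item $\ell(B_k)\le C\big(\log(k+1)+\max_{j\le k}|S_j|\big)$.
\item $\int\tau\,d\mu=0$, and some linear functional of $\tau$ is not a coboundary.
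\item For all $u$, $n\ge1$ and $t>0$,
\[
\PP_u\Big(\max_{k\le n}\ell(B_k)>t\sqrt n\Big)\le\frac C{t^2},\qquad \PP_u\big(\ell(B_n)\le t\big)\le\frac{C(1+t)}{\sqrt n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Jordan--H\"older flag for the action of $L^\circ$ on $\R^d$. On each quotient $U$ acts trivially and $D$ acts by scalars. In a suitable basis, each $h\in L^\circ$ is therefore block upper triangular, and its $i$th diagonal block is $e^{\chi_i(\Pi h)}$ times an orthogonal matrix. The functionals $\chi_i$ span $\mathfrak d^*$, and they sum to zero when counted with multiplicity. Comparing $|h|$ with the spectral radius gives (a).

A block of $B_k$ is a sum of at most $Ck^d$ products. Each product has at most $d$ off-diagonal factors, separated by runs of diagonal factors. Each run has norm at most $\exp(C\max_{j\le k}|S_j|)$. This gives (b).

By (a) and $\lambda(B)=0$, the mean of $\tau$ is zero. Some periodic return of $B$ has an eigenvalue off the unit circle, so some $\chi_i\circ\tau$ has a nonzero periodic sum. This gives (c).

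The first bound in (d) follows from (b), Lemma \ref{lem:gibbs}(b) and Doob's inequality. The second follows from (a), (c) and Lemma \ref{lem:gibbs}(c).
\end{proof}

\section{The K-property}\label{sec:K}

Let $E=X^-\times N$ and $\pi=\mu^-\times\nu$. For $(x,y)\in X\times N$, let $\xi_k=(u_k,y_k)\in E$ consist of the past of $T^kx$ and the point $y_k=B_k(x)y$. Under $\mu\times\nu$, the sequence $(\xi_k)$ is a stationary Markov chain with marginal $\pi$. It moves from $(u,y)$ to $(ua,B(ua)y)$ with probability $\PP_u(a)$. For $\xi=(u,y)$ we write $\PP_\xi=\PP_u$.

\begin{prop}\label{prop:K}
$F$ has the K-property.
\end{prop}

\begin{proof}
The state $\xi_k$ determines $\xi_{k-1}$. So the $\sigma$-algebras $\sigma(\xi_k)$ increase, they generate, and $F$ shifts them. We must show that their intersection is trivial. For this it suffices that $Q^n\Psi\to0$ in $L^2(\pi)$ for a set of $\Psi$ spanning a dense subspace of the mean zero functions, where $Q$ is the transition operator.

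For H\"older functions of $u$ alone this is Lemma \ref{lem:gibbs}(b). Now let $\Psi(u,y)=\phi(u)\psi(y)$, with $\phi$ bounded, $\psi$ Lipschitz and $\nu(\psi)=0$. Expanding the square and using Theorem \ref{thm:mix}, we get
\[
\int|Q^n\Psi(u,y)|^2d\nu(y)\le C_\Psi\sum_{|w|=|w'|=n}\PP_u(w)\PP_u(w')\,\|B(u|w)B(u|w')^{-1}\|^{-\kappa}.
\]
By Lemma \ref{lem:growth}(a), $\ell(B(u|w)B(u|w')^{-1})\ge c|\Pi B(u|w)-\Pi B(u|w')|$. By Lemmas \ref{lem:growth}(c) and \ref{lem:gibbs}(c), this tends to infinity in probability, uniformly in $u$. So the sum tends to zero uniformly.
\end{proof}

\section{Equidistribution for hulls of exponential growth}\label{sec:exp}

In this section $D$ does not commute with $U$. We show that a definite fraction of the futures of length $\e n$ equidistributes the fiber at the scale $e^{-C\sqrt n}$.

\subsection{An action by similarities}

Let $\mathfrak u$ be the Lie algebra of $U$. Any complement of $[\mathfrak u,\mathfrak u]$ generates $\mathfrak u$, so $\mathfrak d$ has a nonzero weight $\chi$ on $\mathfrak u/[\mathfrak u,\mathfrak u]$. Let $\mathfrak u'$ be the sum of $[\mathfrak u,\mathfrak u]$ and the weight spaces of $\mathfrak u$ with weight different from $\chi$. Give $V=\mathfrak u/\mathfrak u'\ne0$ a $K$-invariant inner product. The formula
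\[
\rho(\exp(Y)r)\,z=\Ad(r)z+(Y\bmod\mathfrak u'),\qquad Y\in\mathfrak u,\ r\in KD,\ z\in V,
\]
defines an action of $L^\circ$ on $V$, in which $h$ is a similarity of ratio $e^{\chi(\Pi h)}$. The projection $L\to U$ given by the Levi decomposition is polynomial, and so is the logarithm on $U$. Therefore
\begin{equation}\label{eq:rho}
\log(1+|\rho(h)0|)\le C(1+\ell(h)).
\end{equation}

The kernel of $\chi\circ\Pi$ and the stabilizer of $0$ both lie in algebraic subgroups of $L$ of smaller dimension. For the kernel, use the equation $\det(\Ad h|_V)^2=1$. The stabilizer is $\exp(\mathfrak u')KD$. Since $D$ maps onto $\R$ under $\chi\circ\Pi$ and $U$ is transitive on $V$, Proposition \ref{prop:reduction}(3) has two consequences:
\begin{enumerate}[(N1)]
\item $\chi\circ\tau$ is not a coboundary;
\item there is no continuous $z:X^-\to V$ with $z(ua)=\rho(B(ua))z(u)$ for all $ua$.
\end{enumerate}

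Given $z_0\in V$, put
\[
z_k=\rho(B_k)z_0,\qquad s_k=\chi(S_k),\qquad \zeta_k=\log(1+|z_k|).
\]
The pair $(u_k,z_k)$ is a Markov chain. It is a Gibbs version of the critical affine recursion studied in \cite{BBE}. The next estimate says that $\zeta_k$ rarely lags far behind $s_k$, whatever the starting point.

\begin{prop}\label{prop:lag}
For all $u\in X^-$, $z_0\in V$, $n\ge1$ and $R>0$,
\[
\PP_u(\zeta_n\le s_n-R)\le Ce^{-cR}.
\]
\end{prop}

\begin{proof}
Let $\Delta_k=s_k-\zeta_k+\zeta_0$. Since $\zeta_0\ge0$, it suffices to bound $\EE\sup_ke^{c\Delta_k}$ uniformly in the initial state. We have $1+|z_{k+1}|=e^{s_{k+1}-s_k}(1+|z_k|)+O(1)$. The increments of $s_k$ and $\zeta_k$ are bounded, and so
\begin{equation}\label{eq:inc}
|\Delta_{k+1}-\Delta_k|\le C_1e^{-\zeta_k}.
\end{equation}

\textit{Step 1: Excursions away from the origin.}
By (N1) and Lemma \ref{lem:gibbs}(c), choose $l$ with $\EE_ue^{-s_l}\ge4$ for all $u$. By \eqref{eq:inc}, choose $b_1$ so that $\zeta_0\ge b_1$ forces $|\Delta_l|\le\log2$. Since $\zeta_l=\zeta_0+s_l-\Delta_l$,
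\[
\EE\big(e^{-\zeta_l}-e^{-\zeta_0}\big)\ge e^{-\zeta_0}\qquad\text{whenever }\zeta_0\ge b_1.
\]
Let $\sigma\in[0,\infty]$ be the first multiple of $l$ with $\zeta_\sigma<b_1$. Apply the last inequality at the times $jl<\sigma$ and sum. The left side telescopes, so $\EE\sum_{jl<\sigma}e^{-\zeta_{jl}}\le1$. By \eqref{eq:inc}, the total variation
\[
\Theta=\sum_{k<\sigma}|\Delta_{k+1}-\Delta_k|
\]
satisfies $\EE\Theta\le C_2$ from every initial state. Markov's inequality and the strong Markov property at multiples of $l$ now give $\PP\big(\Theta>j(2C_2+lC_1)\big)\le2^{-j}$ for all $j\ge1$.

\textit{Step 2: Escape from bounded sets.}
We claim that from every state, the set of reachable states is unbounded. Otherwise its closure $\mathcal O\subset X^-\times V$ is compact and closed under transitions. It projects onto $X^-$ because $T$ is mixing. Suppose $(u,z)$ and $(u,z')$ both lie in $\mathcal O$. Following a common word multiplies $|z-z'|$ by $e^{s_k}$, which can be made arbitrarily large by (N1) and Lemma \ref{lem:gibbs}(c). So $z=z'$. Then $\mathcal O$ is the graph of a continuous map, contradicting (N2).

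Fix $b_2$. Each state with $\zeta\le b_2$ is taken to $\{\zeta>b_2\}$ by some word, and the same word works for nearby states. By compactness these words can be taken of bounded length, and hence of probability bounded below. So the first time $\sigma'$ with $\zeta_{\sigma'}>b_2$ has an exponential tail, uniformly in the initial state.

\textit{Step 3: Negative drift.}
By Lemma \ref{lem:gibbs}(b) and optional stopping, $|\EE s_{\sigma'}|\le C_3$, where $C_3$ does not depend on $b_2$. Take $b_2=b_1+C_2+C_3+1$.

A \emph{round} starts at a state with $\zeta<b_1$. It runs until $\zeta>b_2$, and then continues for the time $\sigma$ of Step 1, computed from the new state. Let $\Theta'$ be the total variation of $\Delta$ during the round, and let $\Xi$ be its net change. By Steps 1 and 2, $\Theta'$ has a uniform exponential tail. In particular $\Xi$ is defined even if the round never ends. Also
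\[
\EE\,\Xi\le C_3-(b_2-b_1)+C_2=-1.
\]
So there is $c>0$ such that, uniformly in the initial state,
\[
\EE e^{c\Xi}\le1-c/2,\qquad \EE e^{c\Theta'}\le2,\qquad \EE e^{c\Theta}\le2.
\]
From an arbitrary initial state, wait until $\sigma_0=\sigma$ and then perform successive rounds, ending at the times $\sigma_1,\sigma_2,\dots$. The strong Markov property gives $\EE[e^{c\Delta_{\sigma_j}};\sigma_j<\infty]\le2(1-c/2)^j$. Hence
\[
\EE\sup_ke^{c\Delta_k}\le2+4\sum_{j\ge0}(1-c/2)^j<\infty.\qedhere
\]
\end{proof}

Fix a letter $a$ for the rest of the section.

\begin{cor}\label{cor:spread}
For every $\Lambda>0$ there is $c_\Lambda>0$ with the following property. For all large $m$ there are probability measures $\gamma_u\le c_\Lambda^{-1}\PP_u$ on the words of length $m$ ending in $a$, measurable in $u\in X^-$, such that
\[
\sum_{w,w'}\gamma_u(w)\gamma_u(w')\,\|B(u|w)B(u|w')^{-1}\|^{-\kappa}\le e^{-\Lambda\sqrt m}.
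\]
\end{cor}

\begin{proof}
Let $\Lambda'$ be a large constant. Let $\gamma_u$ be $\PP_u$ conditioned on the event that $s_m\ge2\Lambda'\sqrt m$ and $w_m=a$. The letter $a$ can be reached from any letter in a fixed number of steps. So, by (N1) and Lemma \ref{lem:gibbs}(a),(c), this event has probability at least some $c_\Lambda>0$, for all $u$ and all large $m$.

Fix $w'$, and take $z_0=\rho(B(u|w'))^{-1}0$. Then $z_m=\rho\big(B(u|w)B(u|w')^{-1}\big)0$. By Proposition \ref{prop:lag} with $R=\Lambda'\sqrt m$, we have $\zeta_m>\Lambda'\sqrt m$ outside a set of words $w$ of $\gamma_u$-measure at most $Cc_\Lambda^{-1}e^{-c\Lambda'\sqrt m}$. When $\zeta_m>\Lambda'\sqrt m$, \eqref{eq:rho} gives $\ell(B(u|w)B(u|w')^{-1})\ge c\Lambda'\sqrt m-1$.

The sum is therefore at most $Cc_\Lambda^{-1}e^{-c\Lambda'\sqrt m}$, with $c$ independent of $\Lambda'$. Take $\Lambda'=2\Lambda/c$.
\end{proof}

\subsection{Fiberwise equidistribution}\label{sec:equi}

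Fix $\e\in(0,1/2)$. Let $n$ be large, and put $m=\lfloor\e n\rfloor$.

Choose a past $u_*$ ending in $a$. By Doob's inequality there is $C$ such that the event $\max_{j\le n-m}|S_j|\le C\sqrt n$ has $\PP_{u_*}$-probability at least $1/2$. Let $\omega$ be $\PP_{u_*}$ conditioned on this event, as a measure on words of length $n-m$. Since $\tau$ is H\"older, replacing $u_*$ by another past ending in $a$ changes each $S_j$ by a bounded amount. So Lemmas \ref{lem:gibbs}(a) and \ref{lem:growth}(b) give a constant $C_0$ such that, for every past $u$ ending in $a$,
\begin{equation}\label{eq:follow}
\omega\le C_0\PP_u,\qquad \|B(u|v_1\cdots v_j)\|\le e^{C_0\sqrt n}\quad(v\in\supp\omega,\ j\le n-m).
\end{equation}

Let $\delta=e^{-3C_0\sqrt n}$. Choose a partition of unity $\{\phi_i\}$ on $N$ with at most $C\delta^{-\dim G}$ members, with supports of diameter at most $\delta$, and with $\|\phi_i\|_{\Lip}\le C/\delta$. Given measures $\gamma_u$ as in Corollary \ref{cor:spread}, define for $\xi=(u,y)$
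\[
p_i(\xi,v)=\sum_w\gamma_u(w)\,\phi_i\big(B(u|wv_1\cdots v_m)y\big),\qquad
e_n(\xi)=\sum_v\omega(v)\sum_i|p_i(\xi,v)-\nu(\phi_i)|.
\]

\begin{prop}\label{prop:equi}
If $\Lambda$ is large enough in terms of $\e$, then $\int e_n\,d\pi\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Fix $u$ and $v$, and put
\[
h_w=B(u|wv_1\cdots v_m)=B(uw|v_1\cdots v_m)B(u|w).
\]
By \eqref{eq:follow}, $\|h_wh_{w'}^{-1}\|\ge e^{-2C_0\sqrt n}\|B(u|w)B(u|w')^{-1}\|$. Theorem \ref{thm:mix} and Corollary \ref{cor:spread} give
\[
\int|p_i-\nu(\phi_i)|^2d\nu(y)\le C\delta^{-2}\sum_{w,w'}\gamma_u(w)\gamma_u(w')\|h_wh_{w'}^{-1}\|^{-\kappa}\le C\delta^{-2}e^{2\kappa C_0\sqrt n-\Lambda\sqrt m}.
\]
Take square roots, sum over $i$, and average over $u$ and $v$. We get
\[
\int e_n\,d\pi\le C\exp\big((3\dim G+3+\kappa)C_0\sqrt n-\Lambda\sqrt m/2\big).
\]
This tends to zero once $\Lambda\sqrt\e>2(3\dim G+3+\kappa)C_0$.
\end{proof}

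\section{Separation for hulls of polynomial growth}\label{sec:poly}

In this section $D$ commutes with $U$, so that $L^\circ=D\times KU$. We show that for most pairs of fiber points, no choice of typical base points keeps the two orbits together for most of the time.

\subsection{Polynomially many positions}

Let $\mathcal H_n=\{B_k(x):x\in X,\ 0\le k\le n\}$.

\begin{lemma}\label{lem:net}
There is $a_0\ge1$ such that for $n\ge2$ and $0<\eta<1$ there is a set $\mathcal N(n,\eta)\subset G$ of at most $(n/\eta)^{a_0}$ elements with the following property. For each $h\in\mathcal H_n$ there is $\hat h\in\mathcal N(n,\eta)$ such that $\dist(bh,b\hat h)\le\eta$ for all $b\in\mathcal H_n$.
\end{lemma}

\begin{proof}
Write $h=\exp(t_h)m_h$, with $t_h\in\mathfrak d$ and $m_h\in KU$. For $h\in\mathcal H_n$ we have $|t_h|\le Cn$. We also have $|m_h^{\pm1}|\le Cn^C$, by the proof of Lemma \ref{lem:growth}(b) applied to the $KU$-valued cocycle $\exp(-\tau)B$. So in the Euclidean coordinates $(t_h,m_h)$, the set $\mathcal H_n$ has an $\eta'$-dense subset of size at most $(Cn/\eta')^C$. If $\hat h$ is $\eta'$-close to $h$ in these coordinates, then
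\[
b\hat hh^{-1}b^{-1}=\exp(t_{\hat h}-t_h)\,m_b\,m_{\hat h}m_h^{-1}\,m_b^{-1}
\]
is within $Cn^C\eta'$ of the identity. Its distance to the identity is $\dist(bh,b\hat h)$. Take $\eta'=\eta/(Cn^C)$.
\end{proof}

\subsection{Regular blocks and matches}

Put
\[
n_k=((k-1)!)^{16},\qquad r_k=k\sqrt{n_k},
\]
so that $n_{k+1}=k^{16}n_k$. Fix a large $k_0$ and write $n_*=n_{k_0}$. For $k\ge k_0$, we call $x\in X$ \emph{$k$-regular} if the following two conditions hold.
\begin{enumerate}[(R1)]
\item $\ell(B_t(x))\le r_k$ for $0\le t\le n_k$.
\item If $k=k_0$, then $\ell(B_{n_*}(x))\ge n_*^{1/3}$. If $k=l+1>k_0$, then at most $l^{28}/10$ of the pairs $0\le i<j<l^{16}$ satisfy
\[
\ell\big(B_{jn_l}(x)B_{in_l}(x)^{-1}\big)\le l\,r_l .
\]
\end{enumerate}

By Lemma \ref{lem:growth}(d), (R1) fails with probability at most $Ck^{-2}$, and (R2) fails for $k=k_0$ with probability at most $Cn_*^{-1/6}$. For $k=l+1$, the expected number of pairs counted in (R2) is at most
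\[
\sum_{i<j<l^{16}}\frac{Cl^2}{\sqrt{j-i}}\le Cl^{26}.
\]
So in all cases, $x$ fails to be $k$-regular with probability at most $Ck^{-2}$.

Let $I_k$ be the set of multiples of $n_*$ in $[0,n_k)$. We call $t\in I_k$ \emph{$k$-good for $x$} if $T^{\lfloor t/n_l\rfloor n_l}x$ is $l$-regular for every $l\in[k_0,k]$. Let $X_k$ be the set of $x$ for which at least $9/10$ of the elements of $I_k$ are $k$-good. Each $t$ fails to be $k$-good with probability at most $C\sum_{l\ge k_0}l^{-2}$. So if $k_0$ is large,
\begin{equation}\label{eq:Xk}
\mu(X_k)\ge9/10\qquad\text{for all }k\ge k_0.
\end{equation}

Fix $\delta>0$, independent of $k_0$, with $6\delta\max\|B\|<r_{\rm inj}$. Choose $J=J(k_0)$ so that $\dist(B_s(x),B_s(x'))\le\delta$ for $0\le s\le n_*$ whenever $x$ and $x'$ agree on $[-J,n_*]$. We call $t\in I_k$ a \emph{$(k,\delta')$-match} for $(x,y)$ and $(x',y')$ if
\begin{itemize}
\item $t$ is $k$-good for both $x$ and $x'$;
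\item $x$ and $x'$ agree on $[t-J,t+n_*]$;
\item $\dist(B_s(x)y,B_s(x')y')<\delta'$ for $t\le s\le t+n_*$.
\end{itemize}
Put
\[
\rho_k=\tfrac14+\sum_{k_0\le l<k}l^{-2}\le\tfrac12,\qquad \delta_k=\delta(1+1/k).
\]
Let $\mathcal B_k$ be the set of $(y,y')\in N\times N$ for which \emph{there exist} $x,x'\in X$ such that at least a proportion $\rho_k$ of $I_k$ consists of $(k,\delta_k)$-matches. We call such $x,x'$ \emph{witnesses}. Witnesses are $k$-regular, and $\mathcal B_k$ is open. Let $p_k=(\nu\times\nu)(\mathcal B_k)$.

\begin{prop}\label{prop:sep}
If $k_0$ is large enough, then $p_k\le n_k^{-16a_0}$ for all $k\ge k_0$.
\end{prop}

\begin{proof}
We argue by induction on $k$. None of the constants below depends on $k_0$ or $J$.

\textit{Step 1: The first scale.}
Let $(y,y')\in\mathcal B_{k_0}$, with witnesses $x,x'$. Since $I_{k_0}=\{0\}$, the time $0$ is a match. By the choice of $J$,
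\[
\dist(B_s(x)y,B_s(x)y')<3\delta\qquad(0\le s\le n_*).
\]
Write $y'=\exp(Y)y$ with $|Y|\le6\delta$. Then $|\Ad(B_s(x))Y|\le6\delta$ for all $s\le n_*$. Indeed, if this holds for $s$, then the next vector has norm less than $r_{\rm inj}$. Its norm is therefore at most twice the distance between the corresponding points of $N$.

Approximate $B_{n_*}(x)$ by $\hat h\in\mathcal N(n_*,1/2)$. Then $|\Ad(\hat h)Y|\le C$, and $\ell(\hat h)\ge n_*^{1/3}-C$ by (R2). For each $\hat h$, the set of $Y$ with $|Y|\le1$ and $|\Ad(\hat h)Y|\le C$ has volume at most $C/\|\hat h\|$. Hence, for large $k_0$,
\[
p_{k_0}\le C(2n_*)^{a_0}e^{-n_*^{1/3}}\le n_*^{-16a_0}.
\]

\textit{Step 2: Two distant blocks.}
Let $(y,y')\in\mathcal B_{k+1}$, with witnesses $x,x'$. Call $i\in[0,k^{16})$ \emph{rich} if at least a proportion $\rho_k$ of $in_k+I_k$ consists of $(k+1,\delta_{k+1})$-matches. Since $\rho_{k+1}=\rho_k+k^{-2}$, there are at least $k^{14}$ rich indices. They form at least $k^{28}/4$ pairs. By (R2) for $x$ and for $x'$, there are rich $i<j$ such that the elements
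\[
h_1=B_{in_k}(x),\quad h_2=B_{jn_k}(x),\quad h_1'=B_{in_k}(x'),\quad h_2'=B_{jn_k}(x')
\]
satisfy $\ell(h_2h_1^{-1})>kr_k$ and $\ell(h_2'(h_1')^{-1})>kr_k$.

Put $\eta=\delta/(4k(k+1))$, so that $\delta_{k+1}+4\eta=\delta_k$, and put $\varrho=\eta e^{-r_k}$. Approximate the four elements by $\hat h_1,\hat h_2,\hat h_1',\hat h_2'\in\mathcal N(n_{k+1},\eta)$. Then
\begin{equation}\label{eq:far}
\ell(\hat h_2\hat h_1^{-1})\ge kr_k-C,\qquad \ell(\hat h_2'(\hat h_1')^{-1})\ge kr_k-C.
\end{equation}

The point $T^{in_k}x$ is $k$-regular, because $i$ is rich. Let $b=B_s(T^{in_k}x)$ with $s\le n_k$, and suppose that $\dist(\tilde y,\hat h_1y)\le\varrho$. By (R1), \eqref{eq:metric} and Lemma \ref{lem:net},
\[
\dist(b\tilde y,bh_1y)\le\|b\|\varrho+\dist(b\hat h_1,bh_1)\le2\eta.
\]
The same holds for the primed points. So in the maximum metric, the $\varrho$-ball about $(\hat h_1y,\hat h_1'y')$ lies in $\mathcal B_k$, with witnesses $T^{in_k}x$ and $T^{in_k}x'$. Likewise, the $\varrho$-ball about $(\hat h_2y,\hat h_2'y')$ lies in $\mathcal B_k$.

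\textit{Step 3: Independence.}
Let $\phi=\min\{1,\dist(\cdot,\mathcal B_k^c)/\varrho\}$. Then $\iint\phi\le p_k$ and $\|\phi\|_{\Lip}\le C/\varrho$. By Step 2, each $(y,y')\in\mathcal B_{k+1}$ satisfies
\[
\phi(\hat h_1y,\hat h_1'y')\,\phi(\hat h_2y,\hat h_2'y')=1
\]
for some quadruple in $\mathcal N(n_{k+1},\eta)$ obeying \eqref{eq:far}. Sum over these quadruples, integrate, and apply \eqref{eq:mix2}. We get
\[
p_{k+1}\le(n_{k+1}/\eta)^{4a_0}\left(p_k^2+C\eta^{-2}e^{-(\kappa k-2)r_k}\right).
\]
If $k_0$ is large, then $1/\eta\le n_{k+1}\le n_k^{5/4}$, and the second term in parentheses is at most $n_k^{-32a_0}$. The inductive hypothesis gives
\[
p_{k+1}\le2\,n_{k+1}^{8a_0}\,n_k^{-32a_0}\le n_{k+1}^{-16a_0}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Proposition \ref{prop:K}, $F$ is K. Hence so are its factor $f^q$ and the map $f$.

Factors, powers and roots of Bernoulli systems are Bernoulli \cite{Or}. A weakly mixing finite extension of a Bernoulli system is Bernoulli \cite{Ru1}. So $f$ is Bernoulli if and only if $F$ is. By \eqref{eq:growth}, it remains to prove that $F$ is Bernoulli exactly when $D$ does not commute with $U$.

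\subsection{Very weak Bernoulli partitions}

Let $\bar d_n$ be the transportation distance between laws of names of length $n$, for the normalized Hamming metric. A finite partition is \emph{very weak Bernoulli} if for every $\e>0$ there is $n$ with the following property: given any finite piece of the past of the process, the conditional law of the next $n$ symbols is, on average, within $\e$ of their unconditional law in $\bar d_n$. A system generated by an increasing sequence of such partitions is Bernoulli (\cite{Or}, \cite[Theorems A and B]{OW}).

Give $E$ the maximum metric, truncated at $1$. Let $\xi,\xi'\in E$, and let $\alpha,\alpha'$ be probability measures on words of length $n$ that can follow $\xi$ and $\xi'$. These words determine trajectories $(\xi_k)$ and $(\xi_k')$. Define
\[
W_n(\alpha,\alpha')=\min\ \EE\,\frac1n\sum_{k=1}^n\dist(\xi_k,\xi_k'),
\]
where the minimum is over couplings of $\alpha$ and $\alpha'$. We abbreviate $W_n(\PP_\xi,\PP_{\xi'})$ to $W_n(\xi,\xi')$.

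Call $t>0$ \emph{attainable} if for every $\eta>0$ there are $n\ge1$ and $\mathcal G\subset E$ with $\pi(\mathcal G)>1-\eta$, such that $W_n(\xi,\xi')\le t$ for all $\xi,\xi'\in\mathcal G$.

\begin{lemma}\label{lem:vwb}
If every $t>0$ is attainable, then $F$ is Bernoulli.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be a finite partition of $E$ whose boundary has measure zero. Let $V_s$ be the set of points within distance $s$ of an atom other than their own. Then $\pi(V_s)\to0$ as $s\to0$. The $\bar d_n$ distance between the laws of the $\mathcal Q$-names under $\PP_\xi$ and $\PP_{\xi'}$ is at most
\[
\frac{W_n(\xi,\xi')}s+\EE_\xi\,\frac1n\sum_{k=1}^n\mathbf 1_{V_s}(\xi_k).
\]
Take $n$ from the definition of attainability, with $\eta=t$. The $\pi\times\pi$ average of this bound is at most $3t/s+\pi(V_s)$, which can be made arbitrarily small.

The past of the $\mathcal Q$-process is a function of $\xi_0$, and $\bar d_n$ is convex in each argument. So $\mathcal Q$ is very weak Bernoulli. An increasing sequence of such partitions with diameters tending to zero generates $F$.
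\end{proof}

\subsection{A zero-one law}

The next proposition uses only that $(\xi_k)$ is a stationary Markov chain. The constant $c$ in it may depend on $\e$ in any way.

\begin{prop}\label{prop:01}
Suppose that for every $\e>0$ there are $c\in(0,1/2]$ and sets $E_n\subset E$ with $\pi(E_n)\to1$, such that the following holds. For all $\xi,\xi'\in E_n$ there are probability measures
\[
\alpha\le c^{-1}\PP_\xi,\qquad \alpha'\le c^{-1}\PP_{\xi'}
\]
on words of length $n$ with $W_n(\alpha,\alpha')\le\e$. Then $F$ is Bernoulli.
\end{prop}

\begin{proof}
Fix $\e$ and the corresponding $c$. We show that if $t$ is attainable, then so is every number greater than $c\e+(1-c)t$. Since $1$ is attainable, the infimum $t_*$ of the attainable numbers then satisfies $t_*\le c\e+(1-c)t_*$. Thus $t_*\le\e$ for every $\e$, and Lemma \ref{lem:vwb} applies.

Let $t$ be attainable and let $\eta>0$. Choose $m$ and $\mathcal G$ with $\pi(\mathcal G)>1-\eta$ and $W_m\le t$ on $\mathcal G\times\mathcal G$. Let $n=Jm$ with $J$ large, and put
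\[
\mathcal G'=\Big\{\xi\in E_n:\ \EE_\xi\,\frac1J\sum_{j=0}^{J-1}\mathbf 1_{\mathcal G^c}(\xi_{jm})\le\sqrt\eta\Big\}.
\]
By stationarity and Markov's inequality, $\pi(\mathcal G')>1-2\sqrt\eta$ for large $J$. For $\xi,\xi'\in\mathcal G'$, write
\[
\PP_\xi=c\alpha+(1-c)\bar\alpha,\qquad \PP_{\xi'}=c\alpha'+(1-c)\bar\alpha'.
\]
Then $\bar\alpha$ and $\bar\alpha'$ are probability measures, with $\bar\alpha\le2\PP_\xi$ and $\bar\alpha'\le2\PP_{\xi'}$.

Cut the words into $J$ blocks of length $m$. Let $\bar\alpha_j$ be the conditional law under $\bar\alpha$ of the next block, given the first $j$ blocks. The corresponding conditional law under $\PP_\xi$ is $\PP_{\xi_{jm}}$. By the chain rule for the relative entropy $\mathrm{KL}$,
\[
\sum_{j=0}^{J-1}\EE_{\bar\alpha}\,\mathrm{KL}(\bar\alpha_j\,\|\,\PP_{\xi_{jm}})=\mathrm{KL}(\bar\alpha\,\|\,\PP_\xi)\le\log2.
\]
Let $\epsilon_j$ be the total variation distance between $\bar\alpha_j$ and $\PP_{\xi_{jm}}$. The inequalities of Pinsker and Jensen give $\frac1J\sum_j\EE_{\bar\alpha}\epsilon_j\le J^{-1/2}$. Define $\bar\alpha_j'$ and $\epsilon_j'$ in the same way.

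Now couple $\bar\alpha$ and $\bar\alpha'$ one block at a time. Given the first $j$ blocks of both words, use an optimal coupling of $\bar\alpha_j$ and $\bar\alpha_j'$. The metric is bounded by $1$, so the expected cost of this block is at most
\[
W_m(\xi_{jm},\xi_{jm}')+\epsilon_j+\epsilon_j'\le t+\mathbf 1_{\mathcal G^c}(\xi_{jm})+\mathbf 1_{\mathcal G^c}(\xi'_{jm})+\epsilon_j+\epsilon_j'.
\]
Each random term on the right depends on only one of the two words. Its expectation can therefore be computed under $\bar\alpha$ or $\bar\alpha'$. Averaging over $j$ gives $W_n(\bar\alpha,\bar\alpha')\le t+4\sqrt\eta+2J^{-1/2}$. Combining this coupling with that of $\alpha$ and $\alpha'$, we get
\[
W_n(\xi,\xi')\le c\e+(1-c)t+4\sqrt\eta+2J^{-1/2}\qquad(\xi,\xi'\in\mathcal G').
\]
Since $\eta$ is arbitrarily small and $J$ is arbitrarily large, the claim follows.
\end{proof}

\subsection{Exponential growth implies Bernoulli}

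Suppose that $D$ does not commute with $U$. We verify the hypothesis of Proposition \ref{prop:01}, in the notation of Section \ref{sec:equi}. Fix $\e\in(0,1/2)$, choose $\Lambda$ as in Proposition \ref{prop:equi}, and let $E_n=\{e_n\le\e\}$. Then $\pi(E_n)\to1$.

For $\xi=(u,y)$ and $\xi'=(u',y')$ in $E_n$, define
\[
\alpha(wv)=\gamma_u(w)\omega(v),\qquad \alpha'(w'v)=\gamma_{u'}(w')\omega(v).
\]
The word $w$ ends in $a$, so \eqref{eq:follow} gives $\alpha\le C_0c_\Lambda^{-1}\PP_\xi$, and similarly for $\alpha'$. This constant does not depend on $n$.

To couple $\alpha$ and $\alpha'$, first draw a common word $v$ according to $\omega$. Given $v$, draw a pair $(w,i)$ with probability
\[
\gamma_u(w)\,\phi_i\big(B(u|wv_1\cdots v_m)y\big),
\]
and draw $(w',i')$ in the same way from $\xi'$. The laws of $w$ and $w'$ are then $\gamma_u$ and $\gamma_{u'}$. The laws of $i$ and $i'$ are $p_i(\xi,v)$ and $p_i(\xi',v)$. We can couple the two draws so that, after averaging over $v$,
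\[
\PP(i\ne i')\le\tfrac12\big(e_n(\xi)+e_n(\xi')\big)\le\e.
\]

Suppose that $i=i'$. Then $y_{2m}$ and $y_{2m}'$ both lie in $\supp\phi_i$, so $\dist(y_{2m},y'_{2m})\le\delta$. For $j>m$, the pasts $u_j$ and $u_j'$ share at least their last $j-m$ letters. Hence $\dist(B(u_j),B(u_j'))\le C\theta^{j-m}$. By \eqref{eq:follow}, the products $B(u_k)\cdots B(u_{j+1})$ with $m\le j\le k\le n$ have norm at most $e^{2C_0\sqrt n}$. Replacing the factors $B(u_j')$ by $B(u_j)$ one at a time and using \eqref{eq:metric}, we get
\[
\dist(y_k,y_k')\le e^{2C_0\sqrt n}\Big(\delta+C\sum_{j>2m}\theta^{j-m}\Big)\qquad(2m\le k\le n).
\]
This tends to zero, because $\delta=e^{-3C_0\sqrt n}$ and $m=\lfloor\e n\rfloor$. Also $\dist(u_k,u_k')\le2^{-m}$ for these $k$.

The first $2m$ times cost at most $2\e$, and the event $i\ne i'$ costs at most $\e$. So $W_n(\alpha,\alpha')\le4\e$ for large $n$. By Proposition \ref{prop:01}, $F$ is Bernoulli.

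\subsection{Polynomial growth implies not Bernoulli}

We use the almost blowing-up property of Bernoulli processes.

\begin{theorem}[{\cite{MS}, \cite[Section III.4]{Sh}}]\label{thm:blow}
Consider the process defined by a finite partition of a Bernoulli system, and let $\e>0$. There are $\gamma>0$ and sets $\mathcal K_n$ of names of length $n$, with probability tending to $1$, such that the following holds for large $n$. If $\mathcal C\subset\mathcal K_n$ has probability at least $e^{-\gamma n}$, then the $\e$-neighborhood of $\mathcal C$ in the normalized Hamming metric has probability at least $1-\e$.
\end{theorem}

Suppose that $D$ commutes with $U$ and that $F$ is Bernoulli. Fix $k_0$, $\delta$ and $J$ as in Section \ref{sec:poly}. Partition $X\times N$ according to the word $x_{-J}\cdots x_0$ and a finite partition of $N$ into sets of diameter less than $\delta/2$. Apply Theorem \ref{thm:blow} with $\e=1/(40n_*)$ to the names on the time interval $[0,n_k]$. Their length is $n=n_k+1$.

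Divide $N$ into cells of diameter at most $\delta e^{-r_k}/2$. We need only $e^{O(r_k)}=e^{o(n)}$ cells. For a cell $\Delta$, let $\mathcal C_\Delta$ be the set of names in $\mathcal K_n$ that belong to points of $X_k\times\Delta$. Call $\Delta$ \emph{heavy} if $\mathcal C_\Delta$ has probability at least $e^{-\gamma n}$.

By \eqref{eq:Xk}, the points of $X_k\times N$ with names in $\mathcal K_n$ have measure at least $9/10-o(1)$. The cells that are not heavy account for only $o(1)$ of this. So for large $k$, the heavy cells have total $\nu$-measure at least $1/2$.

Fix a heavy cell $\Delta$. By Theorem \ref{thm:blow} and \eqref{eq:Xk}, there is a set of $y'\in N$ of measure at least $1/2$ with the following property: for some $x'\in X_k$, the name of $(x',y')$ is $\e$-close to the name of some $(x,\tilde y)\in X_k\times\Delta$.

Each disagreement between these two names lies in at most two of the intervals $[t,t+n_*]$, $t\in I_k$. So at most a proportion $4\e n_*=1/10$ of the intervals contain a disagreement. Since $x,x'\in X_k$, at least $7/10$ of the elements of $I_k$ are $(k,\delta/2)$-matches.

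By (R1), replacing $\tilde y$ by any $y\in\Delta$ moves its orbit by at most $\delta/2$ up to time $n_k$. Hence $(y,y')\in\mathcal B_k$ for every $y\in\Delta$. Summing over heavy cells gives $p_k\ge1/4$ for all large $k$, which contradicts Proposition \ref{prop:sep}. So $F$ is not Bernoulli, and Theorem \ref{thm:main} is proved. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:psl2}]
The base is exponentially mixing \cite{Bo}. So if $\lambda(A)>0$, then $f$ is Bernoulli by \cite[Theorem 1.1]{Do}.

Suppose that $\lambda(A)=0$. Then $L^\circ$ is a connected amenable subgroup of $PSL_2\R$ containing a hyperbolic element. Up to conjugacy, it is either the diagonal group or the upper triangular group. By Theorem \ref{thm:main}, $f$ fails to be Bernoulli exactly in the first case.

In that case the values of $\tilde A$ normalize the diagonal group. They preserve the pair of coordinate axes, so $A$ preserves a field of pairs of lines. Conversely, such a field reduces $A$ to the normalizer of the diagonal group. Then $\dim L\le1$, and we are in the first case.
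\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:example}]
The entries of $A_{\pm n}$ are $O(ne^{n/4})$, so $\|A_{\pm n}\|=O(n^2e^{n/2})$. Since $e^{1/2}<(3+\sqrt5)/2$, the cocycle is fiber bunched with $\beta=1$. It is triangular and $\int\tau=0$, so $\lambda(A)=0$.

The functions $\tau\circ g^n$ are mutually orthogonal, so $\tau$ is not a coboundary. By Liv\v{s}ic's theorem, $A$ has a hyperbolic periodic return. Thus $f$ is K by Theorem \ref{thm:main}.

If $s=0$, then $L^\circ$ is the diagonal group, and $f$ is not Bernoulli. If $s\neq0$, the return at the fixed point $0$ is a nontrivial unipotent. By Proposition \ref{prop:reduction}(2), $L^\circ$ contains a nontrivial unipotent. It is therefore the triangular group, and $f$ is Bernoulli.
\end{proof}

\begin{remark}
We used the Anosov property and fiber bunching only to obtain a subshift with H\"older holonomies. Theorem \ref{thm:main} therefore also holds, with no bunching assumption, for cocycles over a mixing subshift of finite type that depend on finitely many coordinates. For example, consider the skew product of a random walk on $PSL_2\R/\Gamma$ whose steps are the time $\pm1$ maps of the geodesic flow, taken with equal probability. It is not Bernoulli. It becomes Bernoulli as soon as the time one map of the horocycle flow is allowed as a third step, with any positive probability.
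\end{remark}

\end{document}
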